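\documentclass{amsart}

\usepackage{amssymb, amsmath, amsthm, hyperref}

\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{thm}{Theorem}
\renewcommand{\thethm}{\Alph{thm}}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\RP}{\mathbb{R}P}
\newcommand{\CP}{\mathbb{CP}}
\DeclareMathOperator{\Pin}{Pin}
\DeclareMathOperator{\Int}{int}

\begin{document}

\title[Smooth structures via infinite covers]{Smooth structures on non-orientable 4-manifolds via infinite covering spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\emph{Abstract}: We classify up to $h$-cobordism the smooth structures on two infinite families of closed non-orientable 4-manifolds. The connected sum of $k$ copies of $\RP^4$ has exactly $k+1$ classes; in particular, $\RP^4\#\RP^4$ has at least three smooth structures. An irreducible free quotient of $\Sigma_g\times S^2$ has exactly $g+2$ classes, and they give $g+2$ free involutions of the standard $\Sigma_g\times S^2$ that are topologically but not smoothly conjugate. Stable invariants can separate at most two structures on a given manifold. We get past this bound by evaluating $\Pin^+$-bordism on compact pieces of infinite covering spaces. We also prove that one copy of $\CP^2$ undoes every iterated Cappell-Shaneson construction along a projective plane, which answers a question of Torres.

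\section{Introduction}\label{Introduction}

Cappell-Shaneson \cite{CS} constructed a smooth 4-manifold $Q$ that is not diffeomorphic to $\RP^4$, although it is homeomorphic to it \cite{Ruberman, HKT}. Their construction has since been implanted in many other non-orientable 4-manifolds; see \cite{Akbulut, Torres1, BT}. The resulting structures are detected by $\Pin^+$-bordism \cite{Stolz}, and they come in pairs. Work of Kasprowski-Powell \cite{KP} explains why: a homeomorphism type contains at most two stable diffeomorphism classes, so no invariant that ignores $S^2\times S^2$ summands can find a third structure.

Closed non-orientable 4-manifolds with more than two smooth structures were obtained only recently, by Baykur \cite{Baykur}, using the reflection construction of \cite{DHHRS}. For each $n$ he finds an aspherical manifold with $n$ smooth structures, which are told apart by minimal genus and are all smoothly $h$-cobordant. Our first result shows that many structures already occur on connected sums of projective spaces, and that they differ in a much stronger sense. All $h$-cobordisms in this paper are smooth.

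\begin{thm}\label{Theorem A}
For $k\geq 1$ and $0\leq j\leq k$, let $R_{k,j}$ be the connected sum of $j$ copies of $Q$ and $k-j$ copies of $\RP^4$. These manifolds are homeomorphic to $\#^k\RP^4$, and every smooth 4-manifold homeomorphic to $\#^k\RP^4$ is $h$-cobordant to exactly one of them.

In particular, $\RP^4\#\RP^4$, $Q\#\RP^4$ and $Q\#Q$ are homeomorphic and pairwise non-diffeomorphic.
\end{thm}

The $\eta$-invariant of $R_{k,j}$ depends only on the parity of $j$, as pointed out in \cite[Section 3]{Baykur}. In fact $Q\#Q$ and $\RP^4\#\RP^4$ are stably diffeomorphic (Remark \ref{Remark Stable}). We know of no earlier example of a closed 4-manifold with three smooth structures that are pairwise not $h$-cobordant.

The phenomenon does not depend on a connected sum decomposition. Let $\iota$ be the hyperelliptic involution of the closed oriented surface $\Sigma_g$, and put
\begin{equation}\label{Definition Xg}
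X_g=\frac{\Sigma_g\times S^2}{(p,v)\sim(\iota(p),-v)}.
\end{equation}
The manifold $X_0$ is the non-trivial 2-sphere bundle $S(2\gamma\oplus\R)$ over $\RP^2$, whose exotic structure is the subject of Bais-Torres \cite[Theorem A]{BT}. Recall that a 4-manifold is irreducible if one summand is a homotopy sphere in each of its connected sum decompositions.

\begin{thm}\label{Theorem B}
For every $g\geq 1$ there are irreducible smooth 4-manifolds $X_{g,0}=X_g,X_{g,1},\ldots,X_{g,g+1}$ with the following properties.
\begin{enumerate}
\item They are homeomorphic to $X_g$, and every smooth 4-manifold homeomorphic to $X_g$ is $h$-cobordant to exactly one of them.
\item Their orientation covers are diffeomorphic to $\Sigma_g\times S^2$.
\end{enumerate}
Hence the standard $\Sigma_g\times S^2$ admits $g+2$ smooth free orientation-reversing involutions that are topologically conjugate and pairwise not smoothly conjugate.
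\end{thm}

The orientation covers in Theorem \ref{Theorem A} are standard too; the case $k=2$ gives three such involutions of $S^1\times S^3$. By contrast, the examples of \cite{Baykur} have non-diffeomorphic orientation covers.

Theorems \ref{Theorem A} and \ref{Theorem B} rest on Proposition \ref{Proposition Core}. Two copies of the Cappell-Shaneson construction cancel in bordism, but an infinite cover can keep one of them and unwrap the other. If the cover is orientable at infinity and has no room for signature, then the bordism class of its compact part is an invariant. This is in the spirit of the signature-corrected Rochlin invariants of \cite{CS, RS}, and the signature computation adapts an argument of Novikov \cite{Novikov}. Infinite covers are also used in \cite{DHHRS, Baykur}, there in combination with genus bounds.

Our third result goes in the opposite direction. There are two matrices $B^\ast$ and $B^{\ast\ast}$ to which the construction of $Q$ applies, and Torres \cite{Torres2} iterates it with any $r$ choices among them to obtain homotopy projective spaces $Q_r$. We recall them in Section \ref{Section Block}, together with the twisted disk bundle $N=D^2\widetilde{\times}\RP^2$. Akbulut \cite{Akbulut} proved that $Q\#\CP^2\cong\RP^4\#\CP^2$ for the matrix $B^\ast$, and Torres \cite[Section 8]{Torres2} asks whether the following holds.

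\begin{thm}\label{Theorem C}
Let $X$ be a closed smooth 4-manifold that contains a copy of $N$. Let $X'$ be obtained by replacing $N$ with the exterior of an orientation-reversing loop in $Q_r$, for any $r\geq 1$, any matrices and any gluing maps. Then $X'\#\CP^2$ is diffeomorphic to $X\#\CP^2$.
\end{thm}

Combining these results gives arbitrarily large families of knotted 2-spheres of the kind that \cite[Theorem E]{BT} produces in pairs.

\begin{thm}\label{Theorem D}
There are $k+1$ smoothly embedded 2-spheres in $(\#^k\RP^4)\#\CP^2$, and $g+2$ in $X_g\#\CP^2$ for $g\geq 1$, such that any two spheres of the same family are related by a homeomorphism of the ambient manifold but by no diffeomorphism.
\end{thm}

The method has clear limits. It needs an infinite fundamental group and gives finitely many structures on each manifold, so it does not answer Baykur's question \cite{Baykur} about infinitely many. We do not determine the diffeomorphism types inside an $h$-cobordism class, and we do not decide whether $B^\ast$ and $B^{\ast\ast}$ give diffeomorphic manifolds. Nothing below uses the exotic 4-spheres announced in \cite{OpenAI}; summing with a homotopy 4-sphere does not change the $h$-cobordism class.

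Sections \ref{Section Pin} to \ref{Section Smoothings} collect the results that we quote. The invariant is developed in Section \ref{Section Cores}, and Section \ref{Section Dual Sphere} contains a lemma on torus surgery that is needed only for Theorem \ref{Theorem C}. The four theorems are proven in Section \ref{Section Proofs}.

\section{Background, building blocks and the invariant}\label{Section Tools}

\subsection{$\Pin^+$-bordism}\label{Section Pin}
A manifold has a tangential $\Pin^+$-structure if and only if $w_2=0$. The group $\Omega_4^{\Pin^+}$ is $\Z/16$, and the inverse of a class is represented by the same manifold with another structure \cite{KT}. For a closed 4-manifold $P$ with $w_2(P)=0$, let
\[
\beta(P)\subset\Z/16
\]
be the set of bordism classes of all its $\Pin^+$-structures. Then $\beta(P)=-\beta(P)$ and $\beta(P\#P')=\beta(P)+\beta(P')$. A $\Pin^+$-structure on an oriented manifold is a spin structure, and the signature detects $\Omega_4^{\mathrm{Spin}}$. Hence a closed oriented $\Pin^+$ 4-manifold of signature zero is null-bordant.

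By \cite{KT} and \cite{Stolz} (see also \cite[Section 6]{Torres2}),
\begin{equation}\label{Values One}
\beta(\RP^4)=\{\pm1\}\quad\text{and}\quad\beta(Q)=\{\pm 9\}.
\end{equation}
These two sets are disjoint. So are the two sets
\begin{equation}\label{Values Two}
\beta(\RP^4\#\RP^4)=\beta(Q\#Q)=\{0,\pm2\}\quad\text{and}\quad\beta(Q\#\RP^4)=\{8,8\pm2\}.
\end{equation}

\subsection{The Cappell-Shaneson block}\label{Section Block}
Let $N=(D^2\times S^2)/(z,v)\sim(-z,-v)$. This is a tubular neighborhood of $\RP^2\subset\RP^4$, and its complement is a tubular neighborhood $D^3\widetilde{\times}S^1$ of an orientation-reversing loop.

By Kim-Raymond \cite{KR}, the diffeotopy group of $\partial N=S^2\widetilde{\times}S^1$ is $\Z/2\oplus\Z/2$. It is generated by a reflection of the base circle and by the map $\tau$ that rotates the fibers once as one travels around the base. Both extend over $D^3\widetilde{\times}S^1$. The reflection extends over $N$ as $(z,v)\mapsto(\bar z,v)$. Regluing $N\subset X$ by $\tau$ is the operation of twisting an $\RP^2$ in \cite[Section 2.5]{BT}, where it is shown not to change $X\#\CP^2$. We therefore have the following statement.

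\begin{lemma}[Bais-Torres]\label{Lemma Regluing}
Regluing $N\subset X$ by any diffeomorphism of $\partial N$ does not change the diffeomorphism type of $X\#\CP^2$.
\end{lemma}

Up to conjugacy there are two matrices $B\in\mathrm{GL}(3;\Z)$ with $\det B=-1$ and $\det(B^2-I)=1$ \cite[Lemma 5.2]{AR}. They are $B^\ast$ and $B^{\ast\ast}$, with characteristic polynomials
\begin{equation}\label{Polynomials}
\lambda^3-\lambda+1\quad\text{and}\quad\lambda^3-2\lambda^2-\lambda+1.
\end{equation}
Let $M_B$ be the $T^3$-bundle over the circle with monodromy $B$, and let $\alpha$ be its zero section. A circle sum $X\#_{S^1}M_B$ is formed by gluing the exterior of $\alpha$ to the exterior of an orientation-reversing loop in $X$. Put
\[
Q_B=\RP^4\#_{S^1}M_B=N\cup(M_B\setminus\Int\nu(\alpha)).
\]
The manifolds $Q_r$ of \cite{Torres2} are obtained from $\RP^4$ by $r$ successive circle sums of this kind. Each of them has fundamental group $\Z/2$ and contains the original copy of $N$. We write $Q$ for $Q_{B^\ast}$ with the gluing of \cite{CS}.

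\begin{theorem}\label{Theorem Q}
The manifold $Q$ is homeomorphic to $\RP^4$ \cite{Ruberman, HKT}, its universal cover is diffeomorphic to $S^4$ \cite{Gompf1}, and $Q\#\CP^2$ is diffeomorphic to $\RP^4\#\CP^2$ \cite{Akbulut}; see also \cite[Section 2.11]{BT}.
\end{theorem}

Let $N'$ be the exterior of an orientation-reversing loop in $Q$.

\begin{lemma}\label{Lemma Block}
There is a homeomorphism $h:N'\to N$ that is a diffeomorphism near the boundary. The lift of $h|_{\partial N'}$ to the double covers extends to a diffeomorphism $\widetilde{N}'\to\widetilde{N}=D^2\times S^2$.
\end{lemma}

\begin{proof}
A homeomorphism $Q\to\RP^4$ can be isotoped to be a diffeomorphism near the loop \cite[Theorem 8.1A]{FQ}. Homotopic loops in a 4-manifold are isotopic, so we may assume that it takes a tubular neighborhood of the loop to the complement of $N$. Its restriction to $N'$ is $h$.

The cover $\widetilde N'$ is the exterior of a loop in $S^4$, so it is diffeomorphic to $D^2\times S^2$. The lift of $h$ thereby becomes a self-homeomorphism of $D^2\times S^2$ that is smooth on the boundary. The diffeotopy group of $S^1\times S^2$ is $(\Z/2)^3$, generated by reflections of the two factors and the Gluck twist \cite{Gluck}. The reflections extend smoothly over $D^2\times S^2$. The Gluck twist does not extend to a homeomorphism, because the two $S^2$-bundles over $S^2$ are not homeomorphic. So the boundary map is isotopic to a product of reflections, and it extends smoothly.
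\end{proof}

Suppose that $X$ contains disjoint parametrized copies $N_1,\ldots,N_n$ of $N$. For $S\subset\{1,\ldots,n\}$, let $X(S)$ be the result of replacing $N_i$ with $N'$ for every $i\in S$, glued in by $h|_{\partial N'}$. It comes with a homeomorphism
\begin{equation}\label{Marking}
h_S:X(S)\to X,
\end{equation}
which we use to identify the fundamental groups. Three facts will be used repeatedly.
\begin{itemize}
\item Replacing $N\subset\RP^4$ with $N'$ gives $Q$, whatever the gluing map.
\item In a covering space of $X$, a component of the preimage of $N_i$ is either \emph{wrapped}, meaning a copy of $N$, or \emph{unwrapped}, meaning a copy of $D^2\times S^2$. By Lemma \ref{Lemma Block}, the corresponding cover of $X(S)$ is diffeomorphic to the manifold obtained by making the replacement in the wrapped components only.
\item In particular, $X(S)$ and $X$ have diffeomorphic orientation covers.
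\end{itemize}

\subsection{Counting $h$-cobordism classes}\label{Section Smoothings}
Fix a closed smooth 4-manifold $X$, and consider pairs $(X',h')$ with $X'$ smooth and $h':X'\to X$ a homeomorphism. Call two pairs \emph{equivalent} if the manifolds are joined by an $h$-cobordism that induces an inner automorphism of $\pi_1(X)$ under the given identifications.

\begin{lemma}\label{Lemma Count}
There are at most $|H_1(X;\Z/2)|$ equivalence classes.
\end{lemma}

\begin{proof}
A pair determines a smooth structure on the 5-manifold $X\times\R$. By Kirby-Siebenmann \cite[Essays IV and V]{KS}, the isotopy classes of such structures are in bijection with $H^3(X;\Z/2)\cong H_1(X;\Z/2)$. If two pairs determine isotopic structures, there is a diffeomorphism $X'\times\R\to X''\times\R$ that is homotopic to $((h'')^{-1}h')\times\mathrm{id}$. For large $t$, the region between the image of $X'\times\{0\}$ and $X''\times\{t\}$ is an $h$-cobordism \cite{HJ}, and it shows that the pairs are equivalent.
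\end{proof}

\subsection{Cores of open 4-manifolds}\label{Section Cores}

\begin{definition}\label{Definition Core}
Let $M$ be a connected non-orientable smooth 4-manifold without boundary and with $w_2(M)=0$. Let $\widetilde M$ be its orientation cover. A compact codimension zero submanifold $U\subset M$ is a \emph{core} if
\begin{enumerate}
\item each component of $\partial U$ is diffeomorphic to $S^3$ or $S^1\times S^2$,
\item $M\setminus\Int U$ is orientable, and
\item every lift $\partial U\to\widetilde M$ of the inclusion is surjective on $H_2(-;\Q)$.
\end{enumerate}
We write $\widehat U$ for the closed manifold obtained by capping off $\partial U$ with copies of $D^4$ and $S^1\times D^3$.
\end{definition}

Every diffeomorphism of the boundary of a cap extends over the cap, so $\widehat U$ is well defined.

\begin{proposition}\label{Proposition Core}
Let $W$ be a connected covering space of a compact $h$-cobordism between closed 4-manifolds, and write $\partial W=M\sqcup M'$. Suppose that $M$ has a core $U$. Suppose also that there is a closed manifold $P'$ such that every compact subset of $M'$ lies in a core $U'$ with $\widehat{U}'\cong P'$. Then
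\[
\beta(\widehat U)\cap\beta(P')\neq\emptyset.
\]
\end{proposition}

\begin{proof}
\emph{Step 1: a compact bordism.} Lift a deformation retraction of the compact $h$-cobordism to a deformation retraction $r:W\to M$. In a lifted Riemannian metric, $r$ moves points a bounded distance, so it is proper. We may assume that $r$ is smooth, constant along the lines of a collar of $\partial W$, and transverse to $\partial U$. Note that $w_i(W)=r^\ast w_i(M)$.

The manifold $r^{-1}(U)$ is compact and meets $M$ in $U$. Choose a core $U'\subset M'$ with $\widehat U'\cong P'$ whose interior contains $r^{-1}(U)\cap M'$. Let $V$ be the union of $r^{-1}(U)$ and a thin collar $U'\times[0,\delta]$, with the interior corners rounded. Then
\[
\partial V=U\cup C\cup U',
\]
where $C$ is a compact, properly embedded 4-manifold with $\partial C=\partial U\sqcup\partial U'$. The closure $R$ of $W\setminus V$ lies in $r^{-1}(M\setminus\Int U)$, so it is orientable. Orient $R$, and orient $C$ as part of $\partial R$.

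\emph{Step 2: the signature of $C$ is zero.} We use rational coefficients. The orientation of $R$ gives a lift of $R$ to the orientation cover $\widetilde W$. Call its image $W_+$, and let $W_-$ be the closure of its complement. These are oriented 5-manifolds, and they meet in a copy of $C$. Put
\[
K_\pm=\ker\big(H_2(C)\to H_2(W_\pm)\big).
\]
Two cycles in $C$ that bound in $W_+$ have intersection number zero, and the same holds for $W_-$. Thus $K_+$ and $K_-$ are isotropic.

Let $x\in H_2(C)$. Since $\widetilde W\simeq\widetilde M$, condition (3) of Definition \ref{Definition Core} gives a class $y$ in the image of $H_2(\partial U)\to H_2(C)$ such that $z=x-y$ vanishes in $H_2(\widetilde W)$. Let $i_\pm$ be induced by the inclusions $C\subset W_\pm$. By the Mayer-Vietoris sequence, $(i_+z,0)=(i_+z',-i_-z')$ for some $z'\in H_2(C)$. Then $z'\in K_-$ and $z-z'\in K_+$.

The class $y$ comes from $\partial C$, so it lies in the radical of the intersection form. Modulo its radical, $H_2(C)$ is therefore the sum of two isotropic subspaces. One of them has at least half the dimension, so $\sigma(C)=0$.

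\emph{Step 3: comparison in bordism.} Choose a $\Pin^+$-structure on $W$. The induced structure on $\partial V$ is null-bordant. Every $\Pin^+$-structure on $S^3$ or $S^1\times S^2$ extends over the corresponding cap. Attach $(\text{cap})\times[-1,1]$ to $V$ along a bicollar of each component of $\partial C$ in $\partial V$. The result is a $\Pin^+$ null-bordism of
\[
\widehat U\sqcup\widehat C\sqcup\widehat U',
\]
where $\widehat C$ is $C$ with its boundary capped off. The manifold $\widehat C$ is oriented, and $\sigma(\widehat C)=\sigma(C)=0$ by Novikov additivity. Hence $[\widehat C]=0$ and $[\widehat U]=-[\widehat U']$. Since $\beta(P')=-\beta(P')$, the proposition follows.
\end{proof}

\subsection{Surgery on a torus with a dual sphere}\label{Section Dual Sphere}
The next lemma is a form of the light bulb trick. Let $T\times D^2\subset Z$ be a framed tubular neighborhood of a torus in a 4-manifold. Let $\mu=\{pt\}\times\partial D^2$, and let $\ell$ be the push-off to $T\times\partial D^2$ of an essential simple closed curve in $T$. Surgery with a given slope replaces $T\times D^2$ with a copy of $T^2\times D^2$ in which the slope bounds a disk. The result depends only on the slope up to sign.

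\begin{lemma}\label{Lemma Dual Sphere}
Suppose that an embedded 2-sphere with trivial normal bundle meets $T$ transversely in a single point. Then the surgeries with slopes $\ell+\mu$ and $\ell-\mu$ give diffeomorphic manifolds.
\end{lemma}

\begin{proof}
Let $d\subset T$ be a small disk around the intersection point, and put $T_0=T\setminus\Int d$. A regular neighborhood $K$ of the torus and the sphere consists of $T\times D^2$ and a 2-handle attached along $d\times\partial D^2$ with the product framing. Its boundary is
\[
\partial K=(T_0\times\partial D^2)\cup(\partial d\times D^2)=\partial(T_0\times D^2).
\]
Choose a map $\rho:T\to S^1\subset\C$ that equals $1$ near $d$ and has degree one on $\ell$. Define $f:K\to K$ by $f(p,w)=(p,\rho(p)^2w)$ on $T\times D^2$, and by the identity on the 2-handle. It preserves $T\times D^2$ and sends $\ell-\mu$ to $\ell+\mu$.

On $\partial(T_0\times D^2)$ the map $f$ is given by the same formula, so a homotopy of $\rho|_{T_0}$ induces an isotopy of $f|_{\partial K}$. Write $T_0$ as a disk with two bands. Homotope $\rho|_{T_0}$ to equal $1$ on the disk and to depend only on the length coordinate on each band. Then $f|_{\partial K}$ is supported in the boundaries $I\times S^2$ of the two 1-handles of $T_0\times D^2$, where it rotates $S^2$ through an even number of full turns. Since $\pi_1(SO(3))=\Z/2$, it is isotopic to the identity. Therefore $f$ extends to a diffeomorphism of $Z$, which identifies the two surgeries.
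\end{proof}

\section{Proofs of the theorems}\label{Section Proofs}

\subsection{Connected sums of projective spaces: Proof of Theorem \ref{Theorem A}}\label{Section Proof A}
Build $X=\#^k\RP^4$ by attaching $k$ punctured copies of $\RP^4$ to a $k$-punctured 4-sphere, and let $N_i$ be the standard copy of $N$ in the $i$-th summand. Then
\[
X(S)=P_1\#\cdots\#P_k\cong R_{k,|S|},
\]
where $P_i=Q$ for $i\in S$ and $P_i=\RP^4$ otherwise. The group $\pi=\pi_1(X)$ is the free product of $k$ groups $\langle a_i\rangle$ of order two. Every element of order two is conjugate to exactly one $a_i$, and the centralizer of $a_i$ is $\langle a_i\rangle$.

Let $M$ be the cover of $X(S)$ that corresponds to $\langle a_i\rangle$. By the facts just stated, exactly one lift of one summand is covered with degree one, and it is the punctured $P_i$. All the other pieces of $M$ are punctured 4-spheres, by Theorem \ref{Theorem Q}. The pieces are glued along 3-spheres in the pattern of a locally finite tree. Consequently $w_2(M)=0$ and $H_2(\widetilde M;\Q)=0$.

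Let $U$ be any finite connected union of pieces that includes the punctured $P_i$. Its boundary consists of 3-spheres, and the components of its complement are simply connected. So $U$ is a core with $\widehat U\cong P_i$. Every compact subset of $M$ lies in such a core.

Now suppose that $X(S)$ and $X(S')=P_1'\#\cdots\#P_k'$ are $h$-cobordant. The induced automorphism of $\pi$ sends $a_i$ to a conjugate of $a_{\kappa(i)}$ for some permutation $\kappa$. Apply Proposition \ref{Proposition Core} to the cover of the $h$-cobordism that corresponds to $\langle a_i\rangle$. It gives $\beta(P_i)\cap\beta(P'_{\kappa(i)})\neq\emptyset$. By (\ref{Values One}), $i\in S$ if and only if $\kappa(i)\in S'$. Thus
\begin{equation}\label{Conclusion A}
S'=\kappa(S).
\end{equation}
In particular $|S|=|S'|$, so the manifolds $R_{k,j}$ are pairwise not $h$-cobordant.

If the automorphism is inner, then $\kappa$ is the identity and (\ref{Conclusion A}) gives $S=S'$. The $2^k$ pairs $(X(S),h_S)$ are therefore pairwise inequivalent. Since $|H_1(X;\Z/2)|=2^k$, Lemma \ref{Lemma Count} shows that they represent every equivalence class. Hence every smooth manifold homeomorphic to $X$ is $h$-cobordant to some $R_{k,j}$.
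\hfill $\square$

\begin{remark}\label{Remark Stable}
The set $\beta$ is unchanged by connected sum with $S^2\times S^2$. By (\ref{Values Two}), $Q\#\RP^4$ is stably diffeomorphic to neither $\RP^4\#\RP^4$ nor $Q\#Q$. A homeomorphism type contains at most two stable diffeomorphism classes (\cite{KP}; see \cite[Section 3]{Baykur}). So $\RP^4\#\RP^4$ and $Q\#Q$ are homeomorphic and stably diffeomorphic, but not $h$-cobordant. There is no conflict with Proposition \ref{Proposition Core}, because condition (3) of Definition \ref{Definition Core} fails after a stabilization.
\end{remark}

\subsection{Free involutions on $\Sigma_g\times S^2$: Proof of Theorem \ref{Theorem B}}\label{Section Proof B}
Put $X=X_g$ and $n=2g+2$. Around each of the $n$ fixed points of $\iota$, choose an oriented coordinate disk $D_i$ on which $\iota(z)=-z$, with the disks pairwise disjoint. The image of $D_i\times S^2$ in $X$ is a copy $N_i$ of $N$. Define
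\[
X_{g,j}=X(\{1,\ldots,j\}),\qquad 0\leq j\leq g+1.
\]
By Section \ref{Section Block}, these manifolds are homeomorphic to $X$ and their orientation covers are diffeomorphic to $\Sigma_g\times S^2$. This proves Item (2).

\smallskip
\emph{The dihedral covers.} Give $\Sigma_g$ an $\iota$-invariant flat or hyperbolic metric, and let $\Pi$ be its universal cover. The group
\[
\Gamma=\pi_1(X)=\langle a_1,\ldots,a_n\mid a_1^2,\ldots,a_n^2,\ a_1\cdots a_n\rangle
\]
acts on $\Pi\times S^2$, with $a_i$ acting by a half-turn of $\Pi$ about a point over the center of $D_i$ and by the antipodal map of $S^2$. Every element of order two in $\Gamma$ is a half-turn, and it is conjugate to exactly one $a_i$.

Take $i\neq j$, and let $b$ and $c$ be \emph{any} conjugates of $a_i$ and $a_j$. The subgroup $H=\langle b,c\rangle$ is infinite dihedral and preserves the geodesic through the centers of the two half-turns. Normal coordinates along this geodesic give a diffeomorphism
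\begin{equation}\label{Dihedral Cover}
(\Pi\times S^2)/H\cong\frac{S^1\times\R\times S^2}{(z,s,v)\sim(\bar z,-s,-v)}.
\end{equation}
Only two $H$-orbits in $\Pi$ have non-trivial stabilizers. So exactly two lifts of the $N_m$ are wrapped, one over $N_i$ and one over $N_j$. They are tubular neighborhoods of the two projective planes $\{z=\pm1,\ s=0\}$.

Identify $\R\times S^2$ with $S^3$ minus its poles. Then (\ref{Dihedral Cover}) is the complement of a loop in
\[
\frac{S^1\times S^3}{(z,q)\sim(\bar z,-q)}=\RP^4\#\RP^4,
\]
and the two projective planes are the standard ones in the two summands.

Let $M$ be the cover of $X(S)$ that corresponds to $H$. By Section \ref{Section Block}, $M$ is obtained from (\ref{Dihedral Cover}) by making the replacement in the wrapped lifts only. It is therefore the complement of a loop in $P_i\#P_j$, where $P_m=Q$ for $m\in S$ and $P_m=\RP^4$ otherwise. In particular $w_2(M)=0$.

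For large $t$, the submanifold $U=\{|s|\leq t\}$ contains both wrapped lifts. Its boundary is $S^1\times S^2$ and its complement is orientable. The cover $\widetilde M$ is homeomorphic to $S^1\times\R\times S^2$, and each lift of $\partial U$ carries its second homology. So $U$ is a core with $\widehat U\cong P_i\#P_j$, and these cores exhaust $M$.

\smallskip
\emph{Distinguishing the structures.} Suppose that $X(S)$ and $X(S')$ are $h$-cobordant. The induced automorphism $\theta$ of $\Gamma$ sends $a_i$ to a conjugate of $a_{\kappa(i)}$ for some permutation $\kappa$. The description above applies both to $H=\langle a_i,a_j\rangle$ and to $\theta(H)$. Proposition \ref{Proposition Core} and (\ref{Values Two}) then give
\[
|S\cap\{i,j\}|\equiv|S'\cap\{\kappa(i),\kappa(j)\}|\pmod 2
\]
for all $i\neq j$. Writing $S^c$ for the complement of $S$, this says that
\begin{equation}\label{Conclusion B}
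S'=\kappa(S)\quad\text{or}\quad S'=\kappa(S^c).
\end{equation}
Hence $|S'|$ equals $|S|$ or $2g+2-|S|$, and the manifolds $X_{g,0},\ldots,X_{g,g+1}$ are pairwise not $h$-cobordant.

\smallskip
\emph{The list is complete.} If $\theta$ is inner, then $\kappa$ is the identity. By (\ref{Conclusion B}), the $2^{n-1}$ pairs $(X(S),h_S)$ with $n\notin S$ are pairwise inequivalent. Since $|H_1(\Gamma;\Z/2)|=2^{n-1}$, they represent every equivalence class by Lemma \ref{Lemma Count}. If $n\in S$, then (\ref{Conclusion B}) leaves $X(S^c)$ as the only possible representative of the class of $X(S)$. So $X(S)$ and $X(S^c)$ are always $h$-cobordant, and every smooth manifold homeomorphic to $X$ is $h$-cobordant to some $X(S)$ with $|S|\leq g+1$.

It remains to see that $X(S)$ depends only on $|S|$. Any permutation of the disks $D_i/\iota$ is realized by an orientation-preserving diffeomorphism of $\Sigma_g/\iota=S^2$ that respects their coordinates $z^2$. This diffeomorphism lifts to $\Sigma_g$, commutes with $\iota$, and has the form $z\mapsto\pm z$ on each $D_i$. An equivariant isotopy that rotates some of the disks makes every sign positive. The product with the identity of $S^2$ descends to a diffeomorphism of $X$ that permutes the parametrized copies $N_i$ in the prescribed way. This completes the proof of Item (1).

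\smallskip
\emph{Irreducibility and involutions.} The group $\Gamma$ has one end, so it is not a non-trivial free product. In a connected sum decomposition of $X_{g,j}$, one summand is therefore simply connected. After being punctured, this summand lifts to the universal cover, which is homeomorphic to $\R^2\times S^2$ and has trivial intersection form. So the summand has $b_2=0$ and is a homotopy sphere.

Finally, by Item (2) the deck transformations of the orientation covers are free orientation-reversing involutions of $\Sigma_g\times S^2$. The homeomorphisms (\ref{Marking}) lift to topological conjugacies between them. A smooth conjugacy would descend to a diffeomorphism between the quotients, which Item (1) excludes.
\hfill $\square$

\subsection{Connected sums with $\CP^2$: Proof of Theorem \ref{Theorem C}}\label{Section Proof C}
The main step relates the two matrices by a torus surgery to which Lemma \ref{Lemma Dual Sphere} applies. The idea of changing a Cappell-Shaneson monodromy by a twist along a torus is due to Gompf \cite{Gompf2}.

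\begin{proposition}\label{Proposition Two Matrices}
For $B\in\{B^\ast,B^{\ast\ast}\}$ and for any gluing map, $Q_B\#\CP^2$ is diffeomorphic to $\RP^4\#\CP^2$.
\end{proposition}

\begin{proof}
By Lemma \ref{Lemma Regluing}, $Q_B\#\CP^2$ does not depend on the gluing map. By Theorem \ref{Theorem Q}, it is enough to prove that $Q_{B^\ast}\#\CP^2\cong Q_{B^{\ast\ast}}\#\CP^2$ for one convenient gluing.

\smallskip
\emph{Step 1: the torus.} Use coordinates $(x,y,u)$ on $T^3=(\R/\Z)^3$. Let $\chi:\R/\Z\to\R/\Z$ be a smooth map of degree one that vanishes outside a small interval around $1/2$. Define
\begin{gather*}
J(x,y,u)=(y,x,u),\qquad \delta_1(x,y,u)=(x,y+\chi(u),u),\\
\delta_2(x,y,u)=(x,y,u+\chi(x)).
\end{gather*}
Let $M_m$ be the mapping torus of $J\delta_1\delta_2^{\,m}$, with base coordinate $t\in[0,1]$. This map agrees with $J$ near the origin, and it is isotopic rel the origin to the linear map
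\[
\begin{pmatrix} m&1&1\\ 1&0&0\\ m&0&1\end{pmatrix},
\]
whose characteristic polynomial is $\lambda^3-(m+1)\lambda^2-\lambda+1$. For $m=\pm1$ the determinant is $-1$, and the square minus the identity has determinant $1$. By (\ref{Polynomials}), $M_{-1}\cong M_{B^\ast}$ and $M_1\cong M_{B^{\ast\ast}}$, and the diffeomorphisms preserve the zero section $\alpha$.

Let $T\subset M_0$ be the torus $\{x=1/2,\ t=1/2\}$ with its product framing, and let $\ell$ be its $u$-circle. Cutting $M_0$ along the fiber $t=1/2$ and regluing by $\delta_2^{\pm1}$ is the same as surgery on $T$ with the two slopes $\ell\pm\mu$; compare \cite[Section 2]{Gompf2}. These surgeries take place away from $\alpha$.

\smallskip
\emph{Step 2: an annulus dual to $T$.} Near the origin, use the coordinates $s=x-y$ and $w=(x+y,u)\in\R^2$, in which $J(s,w)=(-s,w)$. For small $\varepsilon$, the box $\{|s|\leq\varepsilon,\ |w|\leq2\varepsilon\}$ sweeps out a neighborhood
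\[
\nu(\alpha)=Mb\times D^2,
\]
where $Mb$ is a M\"obius band. The two arcs $\{(e,0,0)\}$ and $\{(0,e,0)\}$, with $\varepsilon\leq e\leq1-\varepsilon$, are disjoint and are interchanged by $J\delta_1$. They sweep out an embedded annulus $A$ in $M_0\setminus\Int\nu(\alpha)$ with
\[
\partial A=\partial Mb\times\{(\pm\varepsilon,0)\}.
\]
The first arc crosses $\{x=1/2\}$ once and the second misses it, so $A$ meets $T$ transversely in one point. The monodromy $J\delta_1$ equals $J$ near $\{u=0\}$, so $\partial/\partial u$ is a nowhere zero normal field on $A$.

\smallskip
\emph{Step 3: capping off the annulus.} Write $\RP^4=S^4/\pm1$ with $S^4\subset\C\times\R\times\C$. Write $Mb\times D^2$ as the set of $(\phi,s,w)$, where $\phi\in\R/2\pi\Z$ and $w\in\C$, modulo $(\phi,s,w)\sim(\phi+\pi,-s,w)$. The formula
\begin{equation}\label{Embedding}
(\phi,s,w)\longmapsto\Big[\sqrt{1-s^2-|w|^2}\,e^{i\phi},\ s,\ e^{i\phi}w\Big]
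\end{equation}
identifies $Mb\times D^2$ with a tubular neighborhood of $\RP^1$. Its exterior is $N$, and we use (\ref{Embedding}) to glue $N$ to the exterior of $\alpha$.

The curve $\partial Mb\times\{0\}$ bounds the disk
\[
\Delta=\{[z,s,0]:s\geq\varepsilon\}\subset N,
\]
whose normal bundle is trivialized by the last coordinate. Because of the factor $e^{i\phi}$ in (\ref{Embedding}), this trivialization differs by exactly one full twist from the product framing of $\partial Mb\times\{0\}$ in $\partial Mb\times D^2$.

Form the connected sum of the pair $(N,\Delta)$ with $(\CP^2,\CP^1)$, choosing the local orientation so that this twist is cancelled. Since $N$ is non-orientable, either choice gives $N\#\CP^2$ rel boundary. We obtain an embedded 2-handle $\Delta'\times D^2\subset N\#\CP^2$ that is attached along $\partial Mb\times D^2$ by the identity. Hence
\[
A\cup\big(\Delta'\times\{(\pm\varepsilon,0)\}\big)
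\]
is an embedded 2-sphere in $(\RP^4\#_{S^1}M_0)\#\CP^2$. The field $\partial/\partial u$ extends over its two disks, so its normal bundle is trivial. It meets $T$ transversely in one point.

By Lemma \ref{Lemma Dual Sphere}, the surgeries on $T$ with slopes $\ell\pm\mu$ give diffeomorphic manifolds. By Step 1, these are $Q_{B^\ast}\#\CP^2$ and $Q_{B^{\ast\ast}}\#\CP^2$.
\end{proof}

We now deduce Theorem \ref{Theorem C}. Suppose that $P\#\CP^2\cong\RP^4\#\CP^2$, and let $N_P$ be the exterior of an orientation-reversing loop in $P$. This loop is unique up to isotopy in $\RP^4\#\CP^2$, so $N_P\#\CP^2\cong N\#\CP^2$. Let $X'$ be obtained from $X$ by replacing $N$ with $N_P$, using any gluing map. Then $X'\#\CP^2$ is the connected sum of $\CP^2$ with a manifold obtained from $X$ by regluing $N$. Lemma \ref{Lemma Regluing} gives
\begin{equation}\label{Replacement}
X'\#\CP^2\cong X\#\CP^2.
\end{equation}

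It therefore suffices to show that $Q_r\#\CP^2\cong\RP^4\#\CP^2$. We use induction on $r$, starting from $Q_0=\RP^4$. The manifold $Q_r$ is a circle sum $Q_{r-1}\#_{S^1}M_B$. The loop used for this sum can be isotoped into the interior of the copy of $N$ in $Q_{r-1}$. Thus $Q_r$ is obtained from $Q_{r-1}$ by replacing $N$ with the exterior of a loop in $Q_B$, for some gluing map. Proposition \ref{Proposition Two Matrices} and (\ref{Replacement}) give $Q_r\#\CP^2\cong Q_{r-1}\#\CP^2$.
\hfill $\square$

\subsection{Knotted 2-spheres: Proof of Theorem \ref{Theorem D}}\label{Section Proof D}
Let $X$ be $\#^k\RP^4$ or $X_g$, and let $Y_j$ be $R_{k,j}$ or $X_{g,j}$ accordingly. Each $Y_j$ is obtained from $X$ by replacing $j$ disjoint copies of $N$ with $N'$. Applying Theorem \ref{Theorem C} to one copy at a time gives diffeomorphisms
\[
f_j:Y_j\#\CP^2\to X\#\CP^2.
\]
Let $F_j=f_j(\CP^1)$. The homeomorphisms (\ref{Marking}) are the identity on a ball, and we form the connected sums there. So the pairs $(X\#\CP^2,F_j)$ are all homeomorphic to $(X\#\CP^2,\CP^1)$.

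Blowing down $F_j$ gives $Y_j$. A diffeomorphism of $X\#\CP^2$ taking $F_i$ to $F_j$ would therefore give a diffeomorphism $Y_i\to Y_j$. By Theorems \ref{Theorem A} and \ref{Theorem B}, this forces $i=j$.
\hfill $\square$

\end{document}
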